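\documentclass[a4paper,10pt]{article}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\e}{\epsilon}
\newcommand{\ck}{\mathtt{c}_{\kappa}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\ts}{\mathtt{s}}
\newcommand{\vs}{\varsigma}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Spectral stability and instability of small-amplitude\\ deep-water waves for every surface tension}
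\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide, for every surface tension $\kappa\ge0$, the spectral stability of the small periodic traveling waves that bifurcate at the speed of the fundamental mode in deep water. All of them are unstable, with one exception: the slower Wilton ripple at $\kappa=1/2$, whose entire spectrum is purely imaginary. We also describe the Benjamin--Feir eigenvalues uniformly across the critical value $\kappa_c=2/\sqrt3-1$, near which the figure-eight detaches from the origin. For $\kappa>0$ outside a discrete set we determine the whole unstable spectrum. For $\kappa=0$ we prove that the $p$-th high-frequency isola opens for every $p\ge3$, and we compute its size.
\end{abstract}

\tableofcontents

\section{Introduction}
The periodic traveling waves found by Stokes in 1847 are the basic steady solutions of the water-wave problem. Benjamin and Feir \cite{BF} observed that long-wave perturbations destabilize them in deep water. Proofs were given by Bridges--Mielke \cite{BrM} in finite depth and by Nguyen--Strauss \cite{NS} in infinite depth. Berti--Maspero--Ventura showed that the eigenvalues near the origin draw a figure-eight \cite{BMV1}, and later treated the critical depth, where the instability index vanishes \cite{BMV2}. Away from the origin the unstable eigenvalues lie on small closed curves, called isolas. In finite depth there are infinitely many of them \cite{BCMV}. In deep water their leading coefficients vanish, and to our knowledge only the first one had been shown to exist \cite{BMV3}, after the formal and numerical work \cite{CDT}.

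With surface tension, the modulational criterion of Djordjevic--Redekopp \cite{DjRe} was justified in finite depth in \cite{HY,SW,HM}. The papers \cite{HY,SW} also study collisions of eigenvalues away from the origin, and \cite{SW} exhibits spectrally stable waves of finite depth. For deep water there are numerical computations \cite{ZM}, and two rigorous results which are the closest to ours. Normalize gravity to $1$ and the period to $2\pi$, and set
\[
\fR:=\{1/n: n\ge2\},\qquad \kappa_c:=\tfrac{2}{\sqrt3}-1,\qquad
\mathcal U:=\big([0,\kappa_c)\cup(\tfrac12,\infty)\big)\setminus\fR,\qquad
\mathcal S:=(\kappa_c,\tfrac12)\setminus\fR .
\]
Hsiao--Wang \cite{HW} described the four eigenvalues near the origin for $\kappa\notin\fR\cup\{\kappa_c\}$. They found a figure-eight for $\kappa\in\mathcal U$ and imaginary eigenvalues for $\kappa\in\mathcal S$, and they asked for a description of the full spectrum. At $\kappa=1/2$, Hsiao--Maspero--Pasquali--Sun \cite{HMPS} proved that one of the two Wilton ripples is unstable, with a growth rate of order $\e^{7/2}$, where $\e$ is the amplitude. For the other ripple they showed that the six small eigenvalues are imaginary for Floquet exponents in $[\e^2,2\e^2]$. These results do not decide stability for $\kappa\in\mathcal S$, for $\kappa=\kappa_c$, for $\kappa=1/n$ with $n\ge3$, or for the second ripple. We settle all these cases.

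\paragraph{Stability of gravity-capillary waves in deep water.}
Let $\omega(k):=\sqrt{|k|+\kappa|k|^3}$ and $\ck:=\omega(1)$. Let $\cL_\mu$ be the water-wave operator linearized at a traveling wave, with Floquet exponent $\mu$; see Section \ref{sec:2}. The \emph{spectrum} of the wave is the union of the spectra of the $\cL_\mu$, $\mu\in\R$. The wave is \emph{stable} if its spectrum lies in $\im\R$, and \emph{unstable} otherwise.

\begin{theorem}[Classification]\label{thm:main}
Let $\kappa\ge0$. There is $\delta>0$ such that the following holds for every $2\pi$-periodic traveling wave with profile $\eta\ne0$ of zero mean, speed $c$, and $\|\eta\|_{H^4}+|c-\ck|<\delta$.
\begin{enumerate}
\item[(i)] If $\kappa\neq1/2$, the wave is unstable, with an eigenvalue of real part at least $\delta\|\eta\|_{H^4}^2$. One $\delta$ serves for all $\kappa$ in a compact subset of $(0,\infty)\setminus\{1/2\}$.
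\item[(ii)] If $\kappa=1/2$, then up to translation the wave is either an unstable $\pi$-periodic Stokes wave or one of the Wilton ripples
\[
\eta(X)=\e\big(\cos X+\tfrac{\ts}{2}\cos2X\big)+\cO(\e^2),\qquad c=\ck\big(1+\tfrac{\ts}{4}\e\big)+\cO(\e^2),\qquad \e>0,\quad \ts=\pm1 .
\]
The fast ripple $\ts=1$ has an eigenvalue of real part $\frac{\sqrt6}{8}\e\,(1+o(1))$. The slow ripple $\ts=-1$ is stable.
\end{enumerate}
\end{theorem}

The second result concerns the Stokes wave $\eta=\e\cos X+\cO(\e^2)$. It extends the main theorem of \cite{HW} to a full neighborhood of $\kappa_c$. Put
\[
W(\mu,\kappa):=\frac{\omega(1+\mu)+\omega(1-\mu)-2\omega(1)}{\mu^2},\qquad
\mathsf e_{11}:=\frac{2\kappa^2+\kappa+8}{8(1-2\kappa)\ck},\qquad
\mathsf w:=-\frac{\omega''''(1)}{12}\Big|_{\kappa=\kappa_c}=0.0912\ldots
\]

\begin{theorem}[Benjamin--Feir eigenvalues]\label{thm:BF}
Let $\kappa_0\in(0,\infty)\setminus\fR$. For $(\mu,\e,\kappa)$ near $(0,0,\kappa_0)$ and $\mu>0$, two of the four eigenvalues of $\cL_\mu$ near zero are purely imaginary. The other two are
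\begin{equation}\label{eq:BF}
\lambda^\pm=\im\mu\,\mathsf v\pm\frac{\mu}{2}\,\mathsf u\sqrt{-(W+\e^2\mathsf b)(\mu^2W+\e^2\mathsf a)} ,
\end{equation}
where $\mathsf a,\mathsf b,\mathsf u,\mathsf v$ are real analytic in $(\mu,\e^2,\kappa)$. At $\mu=\e=0$ one has $\mathsf u=1$, $\mathsf v=\frac{1-\kappa}{2\ck}$, $\mathsf a=2\mathsf e_{11}$ and, for $\kappa=\kappa_c$,
\begin{equation}\label{eq:b}
\mathsf b=\mathsf b_c:=\frac{132393+116694\sqrt3}{85184}\,\mathtt c_{\kappa_c}=4.2197\ldots
\end{equation}
There are an analytic curve $\kappa_*(\e)=\kappa_c-\frac23\mathtt c_{\kappa_c}\mathsf b_c\,\e^2+\cO(\e^4)$ and constants $C,\mu_0>0$ such that, for small $\e>0$ and $\kappa$ near $\kappa_c$, the set $I:=\{\mu\in(0,\mu_0):\re\lambda^\pm\ne0\}$ has the following form.
\begin{enumerate}
\item[(i)] If $\kappa<\kappa_*(\e)$, then $I$ contains all small $\mu>0$. If $\kappa<\kappa_*(\e)-C\e^4$, then $I=(0,\mu_+)$, and the eigenvalues with their conjugates trace a figure-eight.
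\item[(ii)] If $\kappa>\kappa_*(\e)$, then $I=(\mu_-,\mu_+)$ with $0<\mu_-<\mu_+$, and they trace two isolas which avoid the origin.
\item[(iii)] At $\kappa=\kappa_c$ case (ii) occurs, and as $\e\to0$
\[
\mu_-\sim(\mathsf b_c/\mathsf w)^{1/2}\,\e,\qquad \mu_+\sim(2\mathsf e_{11}/\mathsf w)^{1/4}\,\e^{1/2},\qquad \max_I|\re\lambda^\pm|\sim\tfrac12\mathsf e_{11}\e^2 .
\]
\end{enumerate}
\end{theorem}

We add some comments.
\begin{enumerate}
\item {\sc Relation with \cite{HW}.} One has $W(0,\kappa)=(3\kappa^2+6\kappa-1)/(4\ck^3)$. For $\kappa_0\ne\kappa_c$ this does not vanish, and \eqref{eq:BF} is the formula of \cite{HW}. Their statement on $\mathcal S$ concerns a neighborhood of the origin which depends on $\kappa$. The instability does not end at $\kappa_c$: it leaves that neighborhood, and its growth rate remains of order $\e^2$.
\item {\sc Wilton ripples.} We know of no earlier example of a stable periodic gravity-capillary wave in deep water. The instability of the fast ripple found here occurs at $\mu\sim(18\e/11)^{1/2}$. It is different from, and much stronger than, the one in \cite{HMPS}.
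\item {\sc The full spectrum.} Theorem \ref{thm:full} lists the entire unstable spectrum for $\kappa>0$ outside a discrete set, which answers the question of \cite{HW} for these $\kappa$. Theorem \ref{thm:grav} gives the deep-water counterpart of \cite{BCMV}.
\item {\sc Scope.} Stability is spectral and refers to two-dimensional perturbations. Waves built on two modes neither of which divides the other have speed away from $\ck$ and are not treated. The exceptional set in Theorem \ref{thm:full} is not computed explicitly. In Theorem \ref{thm:grav} the amplitude threshold depends on $p$.
\end{enumerate}

\section{The full unstable spectrum of gravity-capillary waves}\label{sec:2}
\paragraph{The water-wave equations.}
In a frame moving with speed $c$, the surface elevation $\eta$ and the trace $\psi$ of the velocity potential solve
\[
\eta_t=c\eta_X+G(\eta)\psi,\qquad
\psi_t=c\psi_X-g\eta-\frac{\psi_X^2}{2}+\frac{(G(\eta)\psi+\eta_X\psi_X)^2}{2(1+\eta_X^2)}+\kappa\Big(\frac{\eta_X}{\sqrt{1+\eta_X^2}}\Big)_X ,
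\]
where $G(\eta)$ is the Dirichlet--Neumann operator. The theorems are stated for $g=1$. For $\kappa>0$ we often compute in \emph{capillary units}, in which $(1,\kappa)$ is replaced by $(g,1)$ with $g=1/\kappa$. This divides all speeds and eigenvalues by $\sqrt\kappa$. In general $\omega(k)^2=g|k|+\kappa|k|^3$. In formulas at the flat surface $c$ stands for $\omega(1)$.

\paragraph{Traveling waves.}
Let $(X(x),Y(x))$ be the conformal parametrization of the surface, and write
\[
X_x+\im Y_x=e^f,\qquad f=\tau+\im\theta,\qquad J:=e^{2\tau},\qquad D:=-\im\pa_x .
\]
The function $f$ has only negative frequencies, so $\hat\tau_0=0$ and $\hat\theta_n=\im\sgn(n)\hat\tau_n$. The fluid velocity $(V,B)$ on the surface is given by $V-c=-ce^{-\tau}\cos\theta$ and $B=-ce^{-\tau}\sin\theta$. Bernoulli's law and its derivative read
\begin{equation}\label{eq:steady}
\tfrac12c^2e^{-2\tau}+gY-\kappa e^{-\tau}\theta_x=\mathrm{const},\qquad
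c^2\tau_x+\kappa e^\tau(\theta_{xx}-\tau_x\theta_x)=ge^{3\tau}\sin\theta .
\end{equation}
The first equation linearizes to the multiplier $g/|n|-c^2+\kappa|n|$. At $c=\omega(1)$ it vanishes only for $|n|=1$ and $|n|=g/\kappa$. By Lyapunov--Schmidt reduction, every small wave with speed near $\ck$ is given by an analytic function
$\tau=\tau(\alpha,\bar\alpha,\alpha_n,\bar\alpha_n;c,\kappa)$, where $\alpha:=\hat\tau_1$ and $\alpha_n:=\hat\tau_n$. The variable $\alpha_n$ is present only when we work near $\kappa=1/n$.

Give $\alpha,\bar\alpha,\alpha_n,\bar\alpha_n$ the \emph{weights} $1,-1,n,-n$. By translation invariance, $\hat\tau_j$ contains only monomials of weight $j$. For $\kappa\notin\fR$ the small waves are the translates of the even Stokes wave \cite[Theorem 2.1]{HW}, for which $\alpha=\e/2+\cO(\e^3)$.

\paragraph{Linearization.}
After the good-unknown and Levi-Civita changes of variables \cite[Section 2]{HW}, the linearized operator is
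\[
\cL=\begin{bmatrix}\pa_x\circ\frac{c-V}{X_x}&|D|\\[2pt] -\frac{g+(V-c)B_x/X_x}{X_x}+\kappa\Sigma&\frac{c-V}{X_x}\pa_x\end{bmatrix},\qquad
\Sigma=\frac1{X_x}\pa_x\circ\frac{\cos^3\theta}{X_x}\pa_x\circ\frac1{X_x} .
\]
We denote by $\cL_\mu$ its action on functions with frequencies in $\mu+\Z$. Complex conjugation maps the eigenvalues of $\cL_\mu$ to those of $\cL_{-\mu}$.

\begin{lemma}\label{lem:pencil}
The vector $(J\phi,\im w)$ is an eigenvector of $\cL_\mu$ with eigenvalue $\im\sigma$ if and only if $(\phi,w)\ne0$ lies in the kernel of
\[
\cH(\sigma):=\begin{bmatrix}\cA&-L\\-L&|D|\end{bmatrix}=\cH(0)-\sigma\cK,\qquad
L:=\sigma J-cD,\qquad \cK:=\begin{bmatrix}0&J\\J&0\end{bmatrix},\qquad \cA:=\kappa De^\tau D+Q ,
\]
where
\begin{equation}\label{eq:Q}
Q=ge^{3\tau}\cos\theta+c^2\theta_x-\kappa e^\tau(\tau_{xx}+\theta_x^2)
=gJe^f+c^2Df-\kappa e^\tau(f_{xx}-\im\theta_xf_x).
\end{equation}
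For $\mu\notin\Z$ the problem is equivalent to $\cT(\sigma)\phi=0$, where $\cT(\sigma):=\cA-L|D|^{-1}L$.
\end{lemma}
\begin{proof}
One computes $(c-V)/X_x=c/J$ and
\[
J\Sigma J=\pa_x\circ e^\tau\pa_x+\frac{e^\tau(\tau_x\cos\theta+\theta_x\sin\theta)_x}{\cos\theta},\qquad
J^2\,\frac{g+(V-c)B_x/X_x}{X_x}=\frac{ge^{3\tau}}{\cos\theta}+c^2(\theta_x-\tau_x\tan\theta).
\]
Multiply the second row of the eigenvalue equation by $J$. By \eqref{eq:steady}, the terms containing $\tan\theta$ add up to $-ge^{3\tau}\sin^2\theta/\cos\theta$. This gives the first formula for $Q$. Adding $\im$ times the second equation in \eqref{eq:steady} gives the other one.
\end{proof}

\paragraph{The spectrum at the flat surface.}
For $\tau=0$, $\cT(\sigma)$ is the Fourier multiplier
\[
d(\sigma,k):=g+\kappa k^2-\frac{(\sigma-ck)^2}{|k|},\qquad \pa_\sigma d=-2\gamma_k,\qquad \gamma_k:=\frac{\sigma-ck}{|k|}.
\]
Its zeros are $\sigma=ck\pm\omega(k)$, and the sign of $\gamma_k$ is their Krein signature. A \emph{collision of order $p\ge1$} is a pair of modes $l$ and $k=l+p$, $p\in\Z$, with
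\begin{equation}\label{eq:coll}
\sigma_*=cl+\omega(l)=ck-\omega(k),\qquad\text{that is,}\qquad \omega(l)+\omega(l+p)=pc .
\end{equation}
Its Floquet exponent is $\mu_*=l$ modulo $1$. It is \emph{at the origin} if $\sigma_*=0$ and $l\in\Z$, and it is \emph{transversal} if $\omega'(k)+\omega'(l)\neq0$.

By the symmetry $(\sigma,k,l)\mapsto(-\sigma,-l,-k)$ we always take $l\ge-p/2$. We call the collision \emph{outer} if $l>0$ and \emph{inner} if $l<0$. By monotonicity there is one outer collision of order $p$ if $\omega(p)<pc$, that is, if $2\le p<g/\kappa$, and none otherwise. It is always transversal. For $\kappa$ in a compact subset of $(0,\infty)$, the numbers $p$, $l$ and $\sigma_*$ are bounded, because $\omega(k)\ge\sqrt\kappa\,|k|^{3/2}$.

By an \emph{isola} we mean the closed curve traced by two eigenvalues $\lambda,-\bar\lambda$ as $\mu$ runs over a compact interval, when they are off the imaginary axis in its interior and coincide at its endpoints.

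\begin{theorem}[Complete unstable spectrum]\label{thm:full}
There is a set $\fE\supset\fR\cup\{\kappa_c\}$, with no accumulation point in $(0,\infty)$, such that for $\kappa\in(0,\infty)\setminus\fE$ and $0<\e<\e_0(\kappa)$ the spectrum of the Stokes wave off the imaginary axis comes exactly from
\begin{enumerate}
\item[(i)] the Benjamin--Feir figure-eight, if $\kappa\in\mathcal U$;
\item[(ii)] one isola near $\im\sigma_*$, and its conjugate, for each of the finitely many collisions \eqref{eq:coll} away from the origin.
\end{enumerate}
On an isola of order $p$ one has $\max\re\lambda=C\e^p(1+o(1))$ with $C>0$. If $2/3<\kappa<2$, then $\kappa\notin\fE$ and there is no isola.
\end{theorem}

\begin{theorem}[Isolas of pure gravity waves]\label{thm:grav}
Let $\kappa=0$ and $p\ge3$. For $0<\e<\e_p$ the spectrum of the Stokes wave contains an isola near $\im(p^2-1)/4$, on which
\[
\max\re\lambda=\frac{\sqrt{p^2-1}}{4\,p!}\,\e^{p+2}\,(1+o(1)).
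\]
\end{theorem}

\paragraph{Ideas and scheme of proof.}
We take Schur complements of the Hermitian pencils $\cH$ and $\cT$ instead of building a symplectic basis. Related conformal pencils for gravity waves are used in \cite{DP}. That instability requires a collision of opposite signatures is classical \cite{MS}. Near the origin, two changes of unknown factor the discriminant exactly, which allows one factor to degenerate at $\kappa_c$. The stability proof counts negative eigenvalues at three real values of $\sigma$, in the spirit of \cite{KM}.

As in \cite{BCMV}, the leading coupling at a collision involves only the highest harmonics of the wave. We show that it is generically nonzero by continuing it along an algebraic curve to a complex collision of gravity waves. The sum obtained there is a B-spline piece, a special case of the amplitude formula of \cite{hydro}, which we derive directly. The coordinate used for Theorem \ref{thm:grav} and the comparison of $|D|$ with $D$ also appear in \cite{HC}, where they serve to compute simple co-periodic eigenvalues.

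\section{Perturbative Approach to the Colliding Eigenvalues}\label{sec:3}
For $\kappa>0$, $\cH(\sigma)$ is a holomorphic Fredholm family from $H^1\times H^{1/2}$ to its dual. For real $\sigma$ it is self-adjoint and bounded below, with compact resolvent. We write $n(\sigma)$ for the number of its negative eigenvalues. If $\mu\notin\Z$, this is also the number for $\cT(\sigma)$. For $\kappa=0$ we regard $\cH(\sigma)$ as acting from $H^1\times H^1$ to $L^2\times L^2$.

\begin{lemma}\label{lem:loc}
Let $\kappa>0$. Consider waves tending to the flat surface with $c\to\ck$, and eigenvalues $\im\sigma\notin\im\R$ with exponents $|\mu|\le1/2$. Along a subsequence, $(\sigma,\mu)$ tends to $(0,0)$, to a collision, or to its mirror image.
\end{lemma}
\begin{proof}
Let $\cH(\sigma)U=0$ with $U=(\phi,w)$ and $\|\phi\|_{L^2}=1$. Since $\sigma\notin\R$, both $(\cK U,U)$ and $(\cH(0)U,U)$ vanish. The second identity and interpolation bound $\|\phi\|_{H^1}$ and $\||D|^{1/2}w\|_{L^2}$. Testing $L\phi=|D|w$ with $\phi$ then bounds $\sigma$.

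Suppose that the limit $(\sigma_*,\mu_*)$ is not $(0,0)$. Then $w$ is bounded in $H^{1/2}$; if $\mu_*=0$, this follows by testing $Lw=\cA\phi$ with $e^{\im\mu x}$. So $U$ converges in $L^2$ to an eigenvector of the flat problem with $0=(\cK U,U)=2\sum\gamma_k|\hat\phi_k|^2$. It therefore contains modes of both signatures.
\end{proof}

\paragraph{The reduced matrix.}
Fix a collision away from the origin. Call $j\in\mu_*+\Z$ \emph{resonant} if $d(\sigma_*,j)=0$. For $\mu$ near $\mu_*$ we shift the labels $j$ with $\mu$, and we put $\chi_j=e^{\im jx}$ for the resonant modes. For small waves and $(\sigma,\mu)$ near $(\sigma_*,\mu_*)$, a Neumann series solves the problem
\begin{equation}\label{eq:red}
\cH(\sigma)(\phi,w)=\Big(\sum_j(M\xi)_j\chi_j,\,0\Big),\qquad (\phi,\chi_j)=\xi_j ,
\end{equation}
and defines a matrix $M$. The eigenvalues $\im\sigma$ correspond to the zeros of $\det M$. The same holds if the $\chi_j$ are perturbed analytically with the wave.

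For $\chi_j=e^{\im jx}$ and $\mu\notin\Z$, $M$ is the Schur complement of $\cT$ on the resonant modes. It is Hermitian for real $\sigma$, and real for even waves. It is analytic in all variables, except that at integer $\mu$ it is only continuous and analytic from each side. The entry $M_{jj'}$ contains only monomials of weight $j-j'$. Each diagonal entry has one zero near $\sigma_*$, which is real:
\begin{equation}\label{eq:diag}
M_{jj}=(-2\gamma_j+o(1))(\sigma-\sigma_j(\mu)),\qquad \sigma_j'=c+\sgn(\gamma_j)\,\omega'(j)+o(1).
\end{equation}
At a transversal collision, $\sigma_k-\sigma_l$ is thus strictly monotone and vanishes at one $\mu$.

\begin{lemma}\label{lem:isola}
Consider the Stokes wave at a transversal collision with no third resonant mode. Suppose that $M_{kl}=\e^m\,r(\sigma,\mu,\e)$, with $r$ as regular as $M$ and $r_*:=r(\sigma_*,\mu_*,0)\ne0$. Then the non-imaginary eigenvalues in a fixed neighborhood of the collision form one isola, and $\max\re\lambda\sim\varrho:=|r_*|\e^m/(2\sqrt{|\gamma_k\gamma_l|})$.
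\end{lemma}
\begin{proof}
By \eqref{eq:diag}, $\det M=0$ reads $F:=(\sigma-\sigma_k)(\sigma-\sigma_l)+\rho_1\varrho^2=0$. Here $\rho_1$ is close to $1$, real for real $\sigma$, and has bounded derivatives. The function $F$ has two zeros near $\sigma_*$ and is convex for real $\sigma$. So the zeros are nonreal exactly when $\min_\sigma F>0$.

Put $t=(\sigma_k-\sigma_l)/(2\varrho)$ and $\sigma=\frac12(\sigma_k+\sigma_l)+\varrho z$, so that $F/\varrho^2=z^2-t^2+\rho_1$. For $|t|\ge2$ this is negative at $z=0$. For $|t|\le2$ we have $\rho_1\to1$, and its derivatives in $(z,t)$ tend to $0$. Hence $\min F>0$ exactly on one interval of $t$. This interval tends to $(-1,1)$, and on it $z=\pm\im\sqrt{1-t^2}+o(1)$.
\end{proof}

\begin{lemma}\label{lem:pair}
Consider waves tending to the flat surface, with $(c,\kappa)$ convergent, and a transversal collision of the limit problem. Suppose that $|M_{kl}|=2\sqrt{|\gamma_k\gamma_l|}\,\varrho\,(1+o(1))$ as $(\sigma,\mu)\to(\sigma_*,\mu_*)$, where $\varrho>0$. Suppose also that the off-diagonal entries other than $M_{kl},M_{lk}$ are $o(\varrho)$. Then there is an eigenvalue of real part $\varrho(1+o(1))$.
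\end{lemma}
\begin{proof}
Choose $\mu$ with $\sigma_k(\mu)=\sigma_l(\mu)$, and put $\sigma=\sigma_k+\varrho z$ with $z$ near $-\im$. By \eqref{eq:diag}, every $|M_{jj}|$ is at least a constant times $\varrho$. Hence $\det M/\prod_jM_{jj}\to1+z^{-2}$, and Hurwitz's theorem applies.
\end{proof}

\begin{lemma}\label{lem:stab}
Let $\kappa>0$ and fix $\mu$. Suppose that $\cH$ is invertible at three real points $\sigma_1<\sigma_2<\sigma_3$, that $n(\sigma_1)=n(\sigma_3)=1$, and that $n(\sigma_2)$ is even. Then all eigenvalues of $\cL_\mu$ are imaginary.
\end{lemma}
\begin{proof}
Suppose that $\cH(\sigma_0)U_0=0$ with $\sigma_0\notin\R$ and $U_0\ne0$. Then $(\cH(\sigma)U_0,U_0)=0$ for all $\sigma$. So $\cH(\sigma_2)$ is not positive, and $n(\sigma_2)\ge2$.

By Rellich's theorem \cite{Kato}, some analytic eigenvalue branch of $\cH(\sigma)$ is negative at $\sigma_2$ and positive at $\sigma_3$. It has a zero $\sigma_r$ with nonnegative derivative. Thus there is $U_r\ne0$ with $\cH(\sigma_r)U_r=0$ and $(\cK U_r,U_r)\le0$. It follows that
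$(\cH(\sigma_1)U_r,U_r)=(\sigma_r-\sigma_1)(\cK U_r,U_r)\le0$.

Since $\sigma_0\ne\sigma_r$, we have $(\cK U_0,U_r)=0$, and hence $(\cH(\sigma_1)U_0,U_r)=0$. So $\cH(\sigma_1)\le0$ on a two-dimensional space, a contradiction.
\end{proof}

Near the origin we put $\sigma=\mu\vs$, with $\mu>0$ and $\vs$ bounded, and conjugate by $e^{\im\mu x}$.

\begin{lemma}\label{lem:origin}
Consider the Stokes wave for $\kappa\in(0,\infty)\setminus\fR$, or a Wilton ripple for $\kappa=1/2$. Let $M$ be the Schur complement of $\cT(\mu\vs)$ on the modes $\pm1$, respectively $\pm1,\pm2$. Then $M$ extends analytically to $\mu=0$ and is real symmetric for real arguments. There is an odd vector $\xi_0(\e)\ne0$, analytic in $\e$, with $M\xi_0=\cO(\mu)$ and $(M\xi_0,\xi_0)=\cO(\mu^2)$. In particular $\mu^2$ divides $\det M$.
\end{lemma}
\begin{proof}
Let $\Pi_0$ be the projector on constants. Expanding $L|D|^{-1}L$, and using $\sgn(D+\mu)=\sgn D+\Pi_0$ and $\mu|D+\mu|^{-1}=\Pi_0+\cO(\mu)$, we obtain an analytic family
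\[
\cT=\cT_0+\mu\cT_1+\cO(\mu^2),\qquad \cT_0=\cA-c^2|D|,\qquad \cT_1=\cT_1'-(\vs J-c)\Pi_0(\vs J-c).
\]
Here $\cT_0$ preserves parity and $\cT_1'$ reverses it. At the flat surface the kernel of $\cT_0$ is spanned by the listed modes.

Translation invariance gives $\cT_0\phi_0=0$ for the odd function $\phi_0=Y_x/J$. By parity, $(\cT_1\phi_0,\phi_0)=0$. Let $\xi_0$ be the projection of $\phi_0/\e$ on the listed modes. Then $M\xi_0=0$ at $\mu=0$, and $\pa_\mu(M\xi_0,\xi_0)|_{\mu=0}=\e^{-2}(\cT_1\phi_0,\phi_0)=0$.
\end{proof}

\section{Matrix Representation near the Origin}\label{sec:4}
We prove Theorem \ref{thm:BF}. In the basis $(e^{\im x}\pm e^{-\im x})/\sqrt2$, Lemma \ref{lem:origin} gives
\[
M=\begin{bmatrix}a&\mu q\\ \mu q&\mu^2b\end{bmatrix}.
\]
The functions $a,b,q$ are analytic in $(\vs,\mu,\e^2,\kappa)$; they are even in $\e$ because $\e\mapsto-\e$ is a translation by $\pi$. At $\e=0$,
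\begin{equation}\label{eq:flat}
a=\mu^2b,\qquad b=\kappa-\frac{\vs^2}{1-\mu^2},\qquad q=2c(\vs-\vs_0)+\frac{\mu^2\vs^2}{1-\mu^2},\qquad \vs_0:=\frac{g-\kappa}{2c}.
\end{equation}
At $\mu=0$, \eqref{eq:beta2} gives $a=2M_{1,-1}=2\ck\mathsf e_{11}\e^2+\cO(\e^4)$. The eigenvalue equation is $q^2=ab$.

\paragraph{Step 1: factorization.}
We look for bounded holomorphic functions $\rho,\tilde\rho$ on a disc around $\vs_0$, and for numbers $\mathsf A,\mathsf B$, such that identically in $\vs$
\begin{equation}\label{eq:shear}
b-2\rho q+\rho^2a=\mathsf B,\qquad a-2\tilde\rho\tilde q+\tilde\rho^2\mathsf B=\mathsf A,\qquad\text{where }\tilde q:=q-\rho a .
\end{equation}
At $\mu=\e=0$ we have $a\equiv0$, and $q$ has one simple zero. So the first equation is solved by division, and the second by $\tilde\rho=\mathsf A=0$. For each equation the linearization is $(\rho,\mathsf B)\mapsto-2q\rho-\mathsf B$, which is an isomorphism. The implicit function theorem gives real analytic solutions, with $\tilde\rho=\cO(\mu^2,\e^2)$.

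By \eqref{eq:shear},
\[
q^2-ab=\tilde q^{\,2}-a\mathsf B=\hat q^{\,2}-\mathsf A\mathsf B,\qquad \hat q:=\tilde q-\tilde\rho\,\mathsf B=2c(\vs-\vs_0)+\cO(\mu,\e^2).
\]
We invert $\vs\mapsto\hat q$ and split the inverse into its even and odd parts. The two roots are then
\[
\vs^\pm=\vs_0+\cO(\mu,\e^2)\pm\frac{1+\cO(\mu,\e^2)}{2c}\sqrt{\mathsf A\mathsf B},
\]
with real analytic remainders.

\paragraph{Step 2: the two factors.}
Let $\e=0$. Then $d(\mu\vs,\mu\pm1)=\pm\mu(2c+\cO(\mu))(\vs-\vs_\pm)$, where $\vs_--\vs_+=\mu W$. At the zero of $q$ these two numbers are equal, and so $b=cW(1+\cO(\mu))$ there. Evaluating \eqref{eq:shear} at $q=0$ and at $\tilde q=0$ gives
\[
\mathsf B=cW(1+\cO(\mu)),\qquad \mathsf A=\mu^2\mathsf B\,(1+\cO(\mu^2)).
\]
At $\mu=0$, the second identity in \eqref{eq:shear} gives $\mathsf A=2\ck\mathsf e_{11}\e^2+\cO(\e^4)$. Thus, up to analytic factors $c+\cO(\mu)$, we have $\mathsf A=\mu^2W+\e^2\mathsf a$ and $\mathsf B=W+\e^2\mathsf b$. This is \eqref{eq:BF}. The value \eqref{eq:b} is computed in Appendix \ref{app}.

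\paragraph{Step 3: the other two eigenvalues.}
A small fixed disc $|\sigma|<r$ contains four eigenvalues \cite[Lemma 3.1]{HW}. Let $n_0$ be the number of integers $j\neq0$ with $d(0,j)<0$. Fix $R>|\vs_0|+1$. At $\vs=\pm R$ we have $\det M<0$, so $n(\pm R\mu)=n_0+1$.

At $\sigma=\pm r$ the flat operator with $\mu=0$ has two negative directions besides those counted by $n_0$: the mode $0$ and one of the modes $\pm1$. Hence $n(\pm r)=n_0+2$ for small $\mu,\e$. Each of the two intervals $R\mu<\pm\sigma<r$ therefore contains an eigenvalue.

\paragraph{Step 4: the critical value.}
Near $(0,\kappa_c)$ the function $W$ is even in $\mu$. At that point $W=0$, $\pa_\kappa W=3/(2\ck)$ and $\pa_\mu^2W=-2\mathsf w<0$. Moreover $\mathsf a,\mathsf b>0$.

The function $W+\e^2\mathsf a/\mu^2$ decreases strictly from $+\infty$ to a negative value on $(0,\mu_0]$. Let $\mu_+$ be its zero. For $\mu\ge\mu_+$ we have $W+\e^2\mathsf b<0$. Consequently
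\[
I=\{0<\mu<\mu_+:\ W+\e^2\mathsf b<0\}.
\]
Define $\kappa_*(\e)$ by $W+\e^2\mathsf b=0$ at $\mu=0$. The function $W+\e^2\mathsf b$ is uniformly concave in $\mu$, and its slope at $\mu=0$ is $\cO(\e^2)$. So its maximum exceeds its value at $\mu=0$ by $\cO(\e^4)$. This proves (i) and (ii). Statement (iii) follows from $W(\mu,\kappa_c)=-\mathsf w\mu^2+\cO(\mu^4)$. \qed

\section{The Coupling Coefficients}\label{sec:5}
For the Stokes wave, the weights give $M_{kl}=\beta\alpha^p+\cO(\e^{p+2})$ at a collision of order $p$. To compute $\beta$ we may set $\bar\alpha=0$. Then $\tau$ is a power series in $\alpha e^{\im x}$, $\theta=\im\tau$ and $f=0$. By \eqref{eq:Q}, $Q=gJ$.

Now $\cT$ acts triangularly on formal series in the modes $l,l+1,\dots$. Suppose that no mode between $l$ and $k$ is resonant. Then $\beta$ is the unique number for which some $\phi=e^{\im lx}+\cdots$ satisfies $\cT\phi=\beta\alpha^pe^{\im kx}+\cdots$, where the dots denote higher modes.

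Put $\zeta:=\im x+D^{-1}(J-1)$ and $\pa:=J^{-1}D$, so that $\pa e^{j\zeta}=je^{j\zeta}$. Then
\begin{equation}\label{eq:top}
J^{-1}\cT=\kappa\,\pa J^{3/2}\pa+g-(\sigma-c\pa)\,\sgn(D)\,\pa^{-1}(\sigma-c\pa).
\end{equation}
Multiplication by $J^{-1}$ and the passage to the basis $e^{j\zeta}$ are unipotent, so they do not change $\beta$.

By \eqref{eq:steady}, the coefficients of $\tau$ are rational in $\kappa$ and regular at $\kappa=0$. For $(g,\kappa)=(1,0)$, \eqref{eq:steady} becomes $\pa J=J(J-1)$. Therefore
\begin{equation}\label{eq:lambert}
J^{-1}=1-2\alpha e^{\zeta},\qquad \im x=\zeta-2\alpha e^\zeta\qquad(\kappa=0).
\end{equation}

\subsection{Collisions of Low Order}
In this subsection we use capillary units. The function $\Omega(y):=\omega(y)-cy$, $y>0$, is negative exactly between $1$ and $g$. It is strictly convex for $y^2\ge\kappa_cg$. If $\sigma>0$, the resonant modes $y<0$ solve $\Omega(|y|)=\sigma$. The resonant modes $y>0$ are roots of the cubic
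\begin{equation}\label{eq:cubic}
y\,d(\sigma,y)=y^3-c^2y^2+(g+2c\sigma)y-\sigma^2 ,
\end{equation}
which has no negative root. For an inner collision put $k_1=-l$, $k_2=k$, $\omega_i=\omega(k_i)$ and $P=k_1k_2\le p^2/4$. Then \eqref{eq:coll} is equivalent to
\begin{equation}\label{eq:inner}
2\omega_1\omega_2=p\,[(p-1)(g-p)+3P],\qquad\text{where}\quad \omega_1^2\omega_2^2=P\big((g-P)^2+gp^2\big).
\end{equation}

\begin{lemma}[Quartets]\label{lem:quartet}
Let $p=2$.
\begin{enumerate}
\item[(a)] For every $g>2$, the outer collision has $\beta>0$.
\item[(b)] An inner collision other than $l=-1$ exists exactly for $2<g<1/\kappa_c$. It is unique and transversal, it has $\beta>0$, and it is given by
\begin{equation}\label{eq:param}
k=1+\mu,\qquad l=\mu-1,\qquad c=\sqrt3+m,\qquad \sigma_*=\mu m,\qquad m:=\sqrt{1-\mu^2},\quad 0<\mu<1 .
\end{equation}
\item[(c)] For every $g>2$, at one of these collisions each further resonant mode is at distance at least $3$ from all the other resonant modes. If $g$ is an integer, this holds at the outer collision, and these distances exceed $g$.
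\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $\varepsilon:=g-2$. The triangle inequality in $\R^2$ gives $\omega(\frac14)+\omega(\frac94)\ge(4g+\frac{49}4)^{1/2}>2c$, so $l<1/4$. Also $\sqrt{gl}<\omega(l)<2c-\omega(2)<\varepsilon/\omega(2)$. Hence
\[
l<\frac{\varepsilon^2}{2(\varepsilon+2)(\varepsilon+6)}<\frac{\varepsilon}{29}.
\]
The roots of \eqref{eq:cubic} are $l$, $l+2$ and $k_3=g-1-2l$. So $d(\sigma_*,l+1)=(\varepsilon-3l)/(1+l)>0$. By \eqref{eq:stokes},
$J^{3/2}=1+3\alpha e^\zeta+(\frac{15}2+\frac{18}\varepsilon)\alpha^2e^{2\zeta}+\cdots$. All modes from $l$ to $k$ are positive, so \eqref{eq:top} gives
\[
\beta=l(l+2)\Big[\frac{15}2+\frac{18}{\varepsilon}-\frac{9(1+l)^3}{\varepsilon-3l}\Big].
\]
The last fraction is below $10.1(1+l)^3/\varepsilon$. This is less than $12/\varepsilon$ if $\varepsilon\le1$, and less than $18/\varepsilon+2$ if $\varepsilon\ge1$. Hence $\beta>0$.

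(b) Write $\omega(1\pm\mu)=S\pm y$. Then $S^2+y^2=c^2+3\mu^2$ and $2Sy=\mu(g+3+\mu^2)$. The collision condition $S=c$ gives $y=\sqrt3\mu$ and $(c-\sqrt3)^2=1-\mu^2$. The root $c=\sqrt3-m$ is incompatible with $c>\max(1,y)$. This proves \eqref{eq:param} and the range of $g$.

If also $\pa_\mu S=0$, differentiation of the two identities gives $2\sqrt3c=g+3+3\mu^2$. This contradicts $2\sqrt3c=g+3+\mu^2$, so the collision is transversal. Appendix \ref{app} shows that
\begin{equation}\label{eq:betain}
\beta=(1-\mu)\Big(4g-6\mu^2-\frac92\mu-\frac12\Big)+\frac{9gm}{m+2\sqrt3}-\frac{9\mu^2m^2}{3(1-\mu)+2\sqrt3m}.
\end{equation}
Since $g=2+m(m+2\sqrt3)$, the three terms exceed $-3m^2$, $9m^2+4m$ and $-3m$ respectively. Hence $\beta>0$.

(c) Consider the outer collision. The mode $l-1$ is not resonant, since that would require $\omega(1-l)-\omega(l)=\omega(1)$. Any other negative resonant mode lies below $-g$. For the third positive root we have $k_3-l=g-1-3l>1$, and this is not an integer if $g$ is one. So the claim holds at the outer collision unless $g-3l\in\{4,5\}$.

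In the remaining cases, $l<\varepsilon/29$ gives $g\in(4,4.24)$ or $g\in(5,5.35)$, and we use the inner collision. By \eqref{eq:param}, $\mu>0.6$, and $g-2\mu$ lies in $(2.27,2.59)$ or exceeds $3.6$, respectively. The roots $y_0<y_1$ of \eqref{eq:cubic} other than $1+\mu$ have sum $g-\mu$ and product $\mu^2(1-\mu)$. So $y_0<0.15$, and $y_1-\mu$ lies in $(2.1,2.6)$ or exceeds $3.4$. Thus $y_0\notin\mu+\Z$, and $y_1$ is either not in $\mu+\Z$ or at least $4+\mu$. Negative resonant modes other than $l$ lie below $-g<-4$.
\end{proof}

\begin{lemma}[Triads]\label{lem:triad}
Let $p=1$ and $g<1/2$, or let $p=g\ge3$. There is exactly one inner collision of order $p$. It is transversal, and the coefficient of $\hat\tau_p$ in $M_{kl}$ is $3P\ne0$. The only possible further resonant mode is $2-k_1$, and it is not resonant if $p\le3$.
\end{lemma}
\begin{proof}
Here \eqref{eq:inner} reads $2\omega_1\omega_2=3pP$, that is,
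\begin{equation}\label{eq:triad}
4(g-P)^2+4gp^2-9p^2P=0 .
\end{equation}
This quadratic is positive at $P=0$, and negative at $P=p^2/4$ because $2g<p^2$. So it has one simple root in between.

From $p\sigma_*=k_2\omega_1-k_1\omega_2$ we get $p\sigma_*^2=P(g-2P)$. Also $\gamma_k+\gamma_l=p\sigma_*/P$. By \eqref{eq:first}, the coefficient of $\hat\tau_p$ is $-P+2g-2(g-2P)=3P$.

Since $\Omega(k_2)<0$, we have $\sigma_*=\Omega(k_1)>0$ and $k_1<g/p\le1$. By convexity, $\Omega(p+k_1)>-\Omega(p-k_1)=\sigma_*$. So no mode below $l$ is resonant.

The other two roots of \eqref{eq:cubic} have sum $g/p+k_1$. This leaves no candidate for $p=1$. For $p\ge3$ the candidates are $1-k_1$ and, if $k_1>1/2$, also $2-k_1$. The first would require $\omega(k_1)\pm\omega(1-k_1)=c$, which fails because $\Omega>0$ and $\omega<c$ on $(0,1)$. The second gives an inner quartet. For $g=3$, \eqref{eq:param} shows that this quartet has $k_1<1/2$.
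\end{proof}

\begin{lemma}\label{lem:none}
If $1/2<g<3/2$ or $g=2$, all collisions are at the origin.
\end{lemma}
\begin{proof}
There is no outer collision. For $p=1$, the quadratic \eqref{eq:triad} is decreasing on $[0,\frac14]$ and positive at $\frac14$. For $p=2$ we use Lemma \ref{lem:quartet}(b).

Let $p\ge3$; the collision equation is $\Omega(k_1)+\Omega(k_2)=0$. If $k_1^2<\kappa_cg$, both terms are positive. Otherwise convexity shows that the sum is at least $2\Omega(p/2)$, with equality only if $k_1=k_2$. This leaves $g=2$ and $p\in\{3,4\}$. For $p=4$ it forces $k_1=2$. For $p=3$ the two terms have the same strict sign unless $k_1=1$.
\end{proof}

\subsection{Collisions of Arbitrary Order and Proof of Theorem \ref{thm:full}}
Call a collision \emph{regular} if it is transversal, has no third resonant mode, and has $\beta\neq0$.

\begin{lemma}\label{lem:generic}
In each compact subset of $(0,\infty)\setminus\{0\}$, only finitely many $\kappa\notin\fR$ have an irregular collision away from the origin.
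\end{lemma}
\begin{proof}
Only finitely many orders and finitely many candidates for a third mode are involved. Each failure of regularity is the vanishing of an algebraic function on an algebraic curve. It suffices to show that none of these functions vanishes identically.

\emph{Outer collisions.} Take $g=1$. The mode $l$ is an algebraic function of $\kappa$, analytic on $[0,1/p)$. At $\kappa=0$ we have $l=(p-1)^2/4$ and $\sigma_*=(p^2-1)/4>1/4$. There the equation $(\sigma_*-y)^2=y$ has only the roots $l,k$, and $(\sigma_*-y)^2=-y$ has no real root. So no third mode is identically resonant. By \eqref{eq:top} and \eqref{eq:lambert},
\[
\beta\alpha^p=\kappa\, lk\,[e^{p\zeta}](1-2\alpha e^\zeta)^{-3/2}+\cO(\kappa^2),
\]
where $[\,\cdot\,]$ extracts a coefficient. This is nonzero for small $\kappa>0$.

\emph{Inner collisions with $p\le2$.} For $p=1$, Lemma \ref{lem:triad} and the proof of Lemma \ref{lem:none} leave only $\kappa=2$. For $p=2$ we use Lemma \ref{lem:quartet}(b). As $\mu\to0$ in \eqref{eq:param}, the other zeros of $d(\sigma_*,\cdot)$ tend to $0$ or to $\pm1/\kappa_c\notin\Z$, and $d(\sigma_*,\mu)\ne0$. So no third mode is identically resonant.

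\emph{Inner collisions with $p\ge3$.} By \eqref{eq:inner}, in capillary units $(g,P)$ lies on the cubic curve
\[
4P\big((g-P)^2+gp^2\big)=p^2\big[(p-1)(g-p)+3P\big]^2 .
\]
This curve is irreducible. Indeed, its leading form is $4P(g-P)^2$, so a line contained in it has $P$ or $g-P$ constant. If $g-P$ is constant, the coefficients of $P^2$ give $4=(p+2)^2$. If $P$ is constant, the left side must be a square in $g$, so $4P=p^2$. The coefficients of $g^2$ then give $p=2$.

Return to the units $g=1$. In the variables $(\kappa,P)$ the curve is still irreducible, and it contains the point $\kappa=0$, $P=p^2(p-1)^2/4$. Every component of its preimage in the $(\kappa,k_1)$ plane maps onto it. So every component contains a point with
\begin{equation}\label{eq:point}
\kappa=0,\qquad k_i=\omega_i^2,\qquad \omega_1+\omega_2=p,\qquad \omega_1\omega_2=\tfrac12p(p-1).
\end{equation}
Here $\omega_1,\omega_2$ are nonreal and conjugate, $\re k_1=p/2$, and $|k_1|=p(p-1)/2$.

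Only finitely many points of the curve have $k_1\in\Z$. Fix the integer $j$ with $j<k_1<j+1$, so that $0\le j\le(p-1)/2$. Continue $\sgn(D)$ algebraically, as $-1$ on the modes $l+i$ with $i\le j$ and as $+1$ on the others. The quantity $c\omega_1=(p^2c^2+\omega_1^2-\omega_2^2)/(2p)$ is a polynomial in $(\kappa,k_1)$. Hence $\beta$, the numbers $d(\sigma_*,l+i)$ and $c(\omega'(k_2)-\omega'(k_1))$ are rational on the curve. We evaluate them at \eqref{eq:point}.

The last of them equals $1/(2\omega_2)-1/(2\omega_1)\ne0$. The zeros of the two branches of $d$ are $-\omega_1^2,\,-(1-\omega_1)^2$ and $\omega_2^2,\,(1-\omega_2)^2$. In each pair the difference is nonreal. So $d(\sigma_*,l+i)\ne0$ for $i\ne0,p$.

It remains to compute $\beta$. Let $\Pi_+$ be the projector on the modes $e^{\im(l+i)x}$ with $i>j$. Its range is also spanned by the $e^{(l+i)\zeta}$ with $i>j$, and on this range \eqref{eq:top} is diagonal when $\kappa=0$. Since $\sgn D=2\Pi_+-1$, we get
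\[
\beta\alpha^p=-2(\sigma_*-k)\,\frac{\sigma_*-l}{l}\,[e^{k\zeta}]\,\Pi_+e^{l\zeta}=\frac{2\omega_1\omega_2}{l}\,[e^{k\zeta}]\,\Pi_+e^{l\zeta}.
\]
By \eqref{eq:lambert} and Lagrange inversion,
\[
[e^{\im(l+i)x}]\,e^{l\zeta}=\frac{(2\alpha)^i\,l\,(l+i)^{i-1}}{i!},\qquad
[e^{k\zeta}]\,e^{\im(l+i)x}=\frac{(-2\alpha(l+i))^{p-i}}{(p-i)!}.
\]
We sum the products over $j<i\le p$. The full sum over $0\le i\le p$ vanishes, so $\beta$ is a nonzero multiple of
\[
\sum_{i=0}^j(-1)^i\binom pi F(i)=N_jF(j)-\sum_{i<j}N_i\big(F(i+1)-F(i)\big),\qquad F(y):=(k_1-y)^{p-1},\quad N_i:=(-1)^i\binom{p-1}i .
\]
We have $|N_i|\le|N_j|$ for $i\le j$. On $[0,p/2]$ we have $|F'|\le(p-1)|k_1|^{p-2}=\frac2p|k_1|^{p-1}$. So the last sum is at most $(1-\frac1p)|N_j||k_1|^{p-1}$ in modulus. On the other hand, Bernoulli's inequality gives
\[
|F(j)|\ge|\operatorname{Im}k_1|^{p-1}=|k_1|^{p-1}\big(1-(p-1)^{-2}\big)^{\frac{p-1}2}\ge\Big(1-\frac1{2(p-1)}\Big)|k_1|^{p-1}>\Big(1-\frac1p\Big)|k_1|^{p-1}.
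\]
Hence $\beta\ne0$ at \eqref{eq:point}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
Let $\fE$ consist of $\fR$, $\kappa_c$ and the values in Lemma \ref{lem:generic}. By Lemma \ref{lem:loc}, for small $\e$ every non-imaginary eigenvalue lies near the origin or near a collision. Theorem \ref{thm:BF} describes the former; the case $\mu=0$ follows by continuity. Lemma \ref{lem:isola}, with $m=p$, describes the latter. The last assertion is Lemma \ref{lem:none}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:grav}}
Let $(g,\kappa)=(1,0)$. The outer collision of order $p$ has $l=(p-1)^2/4$ and $k=(p+1)^2/4$. As seen above, it has no third resonant mode. Moreover $2\sqrt{|\gamma_k\gamma_l|}=4/\sqrt{p^2-1}$.

Let $\bar J$ be the mean of $J$, and put $y:=\bar J^{-1}\int_0^xJ$. In \eqref{eq:red} we choose $\chi_j=(J/\bar J)e^{\im jy}$, which is analytic in $\e$. Then $M$ is the Schur complement, in the basis $e^{\im jy}$, of
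\[
\frac{\bar J}{J}\,\cH(\sigma)=\begin{bmatrix}\bar J\,Q/J&cD_y-\bar J\sigma\\ cD_y-\bar J\sigma&(\bar J/J)|D|\end{bmatrix}.
\]
Each Taylor coefficient of $M$ in $\e$ involves finitely many modes. It is a finite sum over paths made of entries that connect different modes. These entries are of two types.

(a) The Fourier coefficients of $\bar JQ/J$. We have $f=2\bar\alpha e^{-\im x}+\cO(\bar\alpha^2)$, and $\im y=\zeta$ at $\bar\alpha=0$. So \eqref{eq:Q} and \eqref{eq:lambert} give
\[
\frac QJ=1+2\bar\alpha e^{-\im x}(1-J^{-1})+\cO(\bar\alpha^2)=1+4\alpha\bar\alpha\exp(2\alpha e^{\im y})+\cO(\bar\alpha^2).
\]
By the weights and evenness, the coefficient of $e^{\pm\im ny}$, $n\ge1$, is $\e^{n+2}/n!+\cO(\e^{n+4})$.

(b) The off-diagonal entries of $(\bar J/J)|D|$. Let $C_{\nu j}=\cO(\e^{|\nu-j|})$ be the coefficient of $e^{\im\nu x}$ in $e^{\im jy}$. Since $(\bar J/J)D=D_y$ is diagonal, these entries equal $2\sum_{\nu<0}|\nu|\,C_{\nu j}C_{\nu j'}$.

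Consider the paths from $l$ to $k$. The single step of type (a) contributes $\e^{p+2}/p!$ to leading order. A path with two or more steps, all of type (a), contributes $\cO(\e^{p+4})$. A path with a step of type (b) through $\nu<0$ contributes $|\nu|\,\cO(\e^{p+2(l-\nu)})$.

For $p\ge4$, every $\nu<0$ satisfies $l-\nu\ge2$. For $p=3$ we have $l=1+\mu$, and the only other possibility is $\nu=\mu<0$, which contributes $\cO(|\mu|\e^{p+2})$. In all cases $M_{kl}=\e^{p+2}r$ with $r_*=1/p!$. Lemma \ref{lem:isola} concludes the proof. \qed

\begin{remark}
For $p=2$ the step through $\nu=-3/4$ has the same order as the main term. It adds $-27\sqrt3/512$ to $\sqrt3/8$, which recovers the known growth rate $\frac{37\sqrt3}{512}\e^4$ of \cite{CDT,BMV3}.
\end{remark}

\section{Proof of the Main Result}
\subsection{The Case $\kappa\ne1/2$}
For $\kappa=0$ the claim is contained in \cite{BMV1}. For $\kappa>1/2$ the small waves are Stokes waves, and $W>0>\mathsf a$. The claim follows from \eqref{eq:BF} with $\mu^2=\e^2|\mathsf e_{11}|/W(0,\kappa)$.

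It remains to consider a sequence of nonflat waves tending to the flat surface, with $\kappa\to\kappa_0\in(0,1/2)$ and $c\to\mathtt c_{\kappa_0}$. We must find, along a subsequence, a growth rate bounded below by a constant times $|\alpha|^2+|\alpha_n|^2$. Put $g=1/\kappa_0>2$.

\emph{Case 1: $g\notin\Z$.} Take the collision of Lemma \ref{lem:quartet}(c). Then $M_{kl}=\beta\alpha^2(1+o(1))$ with $\beta>0$. By the weights, the other off-diagonal entries are $\cO(|\alpha|^3)$. Lemma \ref{lem:pair} applies.

\emph{Case 2: $g=n\ge3$ and $\alpha_n/\alpha\to0$.} Take the outer quartet. By Lemma \ref{lem:quartet}(c), the off-diagonal entries have weight $\pm2$ or weight larger than $n$ in modulus. Every monomial of such a weight, other than $\alpha^2$ and $\bar\alpha^2$, is $\cO(|\alpha|^4+|\alpha\alpha_n|+|\alpha_n|^2)=o(|\alpha|^2)$. We conclude as in Case 1.

\emph{Case 3: $g=n\ge3$ and $\alpha=\cO(|\alpha_n|)$.} Take the triad of order $n$. By Lemma \ref{lem:triad}, $M_{kl}=3P\alpha_n(1+o(1))$. A third resonant mode can occur only for $n\ge4$. Its entries have weights $\pm2$ and $\pm(n-2)$, so they are $\cO(|\alpha_n|^2)$. Lemma \ref{lem:pair} gives a growth rate of order $|\alpha_n|$.

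Every sequence has a subsequence of one of these types. This proves Theorem \ref{thm:main}(i). \qed

\subsection{The Case $\kappa=1/2$}
We use capillary units, so $g=2$.

\paragraph{The small waves.}
These are classical \cite{RS}, and we recall the argument. The first equation in \eqref{eq:steady} expands as
\[
\big(2|D|^{-1}-c^2+|D|\big)\tau+c^2\tau^2-\tau|D|\tau+|D|^{-1}(\tau^2-\theta^2)=\mathrm{const}+\cO(\tau^3).
\]
So the bifurcation equations are $(c^2-3)\alpha=3\bar\alpha\alpha_2+\cdots$ and $(c^2-3)\alpha_2=3\alpha^2+\cdots$. They have weights $1$ and $2$, and their coefficients are real by reflection symmetry.

If $\alpha=0$, the wave is $\pi$-periodic. It rescales to a Stokes wave with $\kappa=2$, which is unstable by part (i). Otherwise we translate so that $\alpha>0$, and divide the first equation by $\alpha$. Its imaginary part forces $\alpha_2\in\R$, so the wave is even. Eliminating $c$ gives $\alpha_2^2=\alpha^2+\cO(|\alpha|^3+|\alpha_2|^3)$. We obtain two analytic curves,
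\[
\alpha_2=\ts\alpha+\cO(\alpha^2),\qquad c^2=3+3\ts\alpha+\cO(\alpha^2),\qquad \alpha=\e/2+\cO(\e^2).
\]

\paragraph{The reduced matrix.}
Put $\xi:=2\sqrt3\,\vs-1$, $w_1:=1-\vs^2$ and $w_2:=1-\vs^2/2$. By the formula for $d$ and by \eqref{eq:first}, the matrix of Lemma \ref{lem:origin} on the modes $(1,-1,2,-2)$ is
\begin{equation}\label{eq:M4}
M=\mu\operatorname{diag}(\xi,-\xi,\xi+2,-\xi-2)+\mu^2\operatorname{diag}(w_1,w_1,w_2,w_2)
+\alpha\begin{bmatrix}-3\ts&3\ts&6&0\\3\ts&-3\ts&0&6\\6&0&-6\ts&0\\0&6&0&-6\ts\end{bmatrix}+\cO(\alpha^2,\alpha\mu,\mu^3).
\end{equation}
It is diagonal when $\alpha=0$. On the remaining modes $j$, the flat symbol $(|j|-1)(|j|-2)$ is positive. So $n(\mu\vs)$ is the number of negative eigenvalues of $M$.

\paragraph{The fast ripple.}
Let $\ts=1$. Take $\mu^2=36\alpha/11$ and $\mu\xi=\alpha z$, with $z$ bounded. Then $w_1\to11/12$ and $w_1\mu^2/\alpha\to3$. The diagonal entries of the modes $\pm2$ are $\pm2\mu(1+o(1))$. Eliminating these modes therefore changes the first block by $\cO(\alpha^{3/2})$. The determinant of the resulting block, divided by $\alpha^2$, tends to $-z^2-9$.

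By Hurwitz's theorem there is a root with $|\operatorname{Im}\sigma|\sim3\alpha/(2\sqrt3)$. In the original units this is $\sqrt6\,\e/8$.

\paragraph{The slow ripple.}
Let $\ts=-1$. By Lemma \ref{lem:origin}, $\Delta:=\mu^{-2}\det M$ is analytic. By \eqref{eq:M4},
\begin{equation}\label{eq:Delta}
\Delta=\xi^2(\xi+2)^2\mu^2-36\,\xi(3\xi+4)\,\alpha^2+\cO\big((\mu+\alpha)^3\big).
\end{equation}
The off-diagonal entries are $\cO(\alpha)$ and enter the determinant at least quadratically. So the terms of $\Delta$ of degree $0$ and $1$ in $\alpha$ come from the product of the diagonal entries alone. We verify the hypotheses of Lemma \ref{lem:stab} for all small $\mu,\alpha>0$, using three values of $\xi$.

\emph{First point: $\xi=-2$.} Here
\[
\Delta=-4w_2^2\mu^4(1+\cO(\mu))-48w_2\alpha\mu^2(1+\cO(\mu))-144\alpha^2(1+\cO(\mu,\alpha))<0 .
\]
On the modes $\pm2$, $M$ equals $(w_2\mu^2+6\alpha)(\mathrm{Id}+o(1))$, which is positive. So $n\le2$ and $n$ is odd. Hence $n=1$.

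\emph{Second point: $\xi=-1$.} Here $\Delta=\mu^2+36\alpha^2+\cO((\mu+\alpha)^3)>0$. So $n$ is even.

\emph{Third point.} At $\xi=0$ we have
\[
\Delta=-4w_1^2\mu^4(1+\cO(\mu))-24w_1\alpha\mu^2(1+\cO(\mu))+\alpha^2\,\cO(\mu,\alpha).
\]
This is negative for $\mu\ge R\alpha$, if $R$ is a large fixed constant. In that range we take $\xi=0$. For $\mu\le R\alpha$ we take a fixed $\xi\in(0,1)$ with $\xi(\xi+2)^2R^2<72$. Then \eqref{eq:Delta} gives $\Delta\le-72\xi\alpha^2+\cO(\alpha^3)<0$.

In both ranges, the form $M$ on the vectors $(1,-1,0,0)$ and $(0,0,1,0)$ is
\[
\begin{bmatrix}2w_1\mu^2+12\alpha&6\alpha\\6\alpha&\mu(\xi+2)+w_2\mu^2+6\alpha\end{bmatrix}+o(\alpha+\mu^2),
\]
which is positive definite. So again $n=1$.

By Lemma \ref{lem:stab}, there are $\mu_0,\alpha_0>0$ such that every eigenvalue of $\cL_\mu$ is imaginary for $0<\mu<\mu_0$ and $0<\alpha<\alpha_0$. The same holds for $\mu=0$, because a non-imaginary eigenvalue would persist for small $\mu>0$. For $\mu_0\le\mu\le1/2$ and small $\alpha$, Lemmas \ref{lem:loc} and \ref{lem:none} exclude non-imaginary eigenvalues. Negative exponents follow by conjugation. The slow ripple is stable, and Theorem \ref{thm:main} is proved. \qed

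\appendix
\section{Expansion of the Reduced Matrices}\label{app}
We use capillary units. Let $n>0$ satisfy $g-c^2n+n^2=0$. To first order in $\hat\tau_n$, the $n$-th Fourier coefficients of $e^\tau$, $J$ and $Q$ are $\hat\tau_n$, $2\hat\tau_n$ and $2g\hat\tau_n$. So the entry of $\cT$ between the modes $j$ and $j+n$ is, to first order,
\begin{equation}\label{eq:first}
\hat\tau_n\big[j(j+n)+2g-2\sigma(\gamma_j+\gamma_{j+n})\big].
\end{equation}
We write $t(j)$ for the bracket when $n=1$.

For the Stokes wave, \eqref{eq:steady} and \cite[Theorem 2.1]{HW} give
\begin{equation}\label{eq:stokes}
\hat\tau_2=s\alpha^2+\cO(\alpha^4),\quad s:=\frac{3g}{g-2},\qquad c_\e^2=c^2+h\alpha^2+\cO(\alpha^4),\quad h:=\frac{8g^2+g+2}{2(g-2)} ,
\end{equation}
where $c_\e$ is its speed. Through order $\alpha^2$, the means of $e^\tau,J,Q$ are $1+\alpha^2$, $1+4\alpha^2$ and $g(1+8\alpha^2)$. Their second Fourier coefficients are $(s+\frac12)\alpha^2$, $(2s+2)\alpha^2$ and $g(2s+2)\alpha^2$. Hence the coefficients of $\alpha^2$ in the entries $(j,j)$ and $(j+1,j-1)$ of $\cT$ are
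\begin{align*}
t_0(j)&=j^2+8g-8\sigma\gamma_j+\tfrac hc\,j\gamma_j-4\sigma^2\big(|j+1|^{-1}+|j-1|^{-1}\big),\\
t_2(j)&=(j^2-1)(s+\tfrac12)+(2s+2)\big(g-\sigma(\gamma_{j+1}+\gamma_{j-1})\big)-4\sigma^2/|j| .
\end{align*}
On the modes $\mu\pm1$, the coefficient $M^{(2)}$ of $\alpha^2$ in $M$ has the off-diagonal entry
\begin{equation}\label{eq:beta2}
\beta=t_2(\mu)-\frac{t(\mu)\,t(\mu-1)}{d(\sigma,\mu)},\qquad\text{and}\qquad \beta\to h\quad\text{as }\mu\to0\text{ with }\sigma=\mu\vs .
\end{equation}
Its diagonal entries are $t_0(j)-t(j)^2/d(\sigma,j+1)-t(j-1)^2/d(\sigma,j-1)$, for $j=\mu\pm1$. In the original units $h$ becomes $\kappa h=4\ck\mathsf e_{11}$.

\paragraph{Proof of \eqref{eq:betain}.}
On the curve \eqref{eq:param} we have $\gamma_\mu=-\sqrt3$ and $\gamma_{\mu\pm1}=\mp\big(\sqrt3+m/(1\pm\mu)\big)$. Therefore
\begin{gather*}
d_0:=d(\sigma_*,\mu)=g-3\mu+\mu^2=3(1-\mu)+2\sqrt3m,\qquad t(\mu)=(1+\mu)(2d_0+3\mu),\\
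t(\mu-1)=2d_0+3\mu(1-\mu),\qquad t_2(\mu)=-m^2(s+\tfrac12)+(2s+2)(g-2\mu^2)-4\mu m^2 .
\end{gather*}
Insert these in \eqref{eq:beta2} and use $g-2=m(m+2\sqrt3)$. The result is \eqref{eq:betain}.

\paragraph{Proof of \eqref{eq:b}.}
At $\kappa_c$ we have $g=3+2\sqrt3$, $c=1+\sqrt3$ and $\vs_0=1$. By \eqref{eq:flat}, at $\mu=\e=0$ and $\vs=1$ the functions $a,b,q$ vanish, and $\rho=\lim b/(2q)=-1/(2c)$. Evaluating the first identity in \eqref{eq:shear} at $\vs=1$ gives $\mathsf B|_{\mu=0}=\Lambda\alpha^2+\cO(\alpha^4)$, where
\[
\Lambda:=\lim_{\mu\to0}\mu^{-2}(M^{(2)}v,v),\qquad v:=\tfrac1{\sqrt2}\big(1+\tfrac\mu{2c},\,-1+\tfrac\mu{2c}\big),\qquad \sigma=\mu .
\]
Separating the contribution of the mode $\mu$, we write
\[
M^{(2)}=\begin{bmatrix}N(\mu)&N_\times\\N_\times&N(-\mu)\end{bmatrix}-4\mu\begin{bmatrix}1&1\\1&1\end{bmatrix}-\frac{\mathbf t\,\mathbf t^{\top}}{g+\cO(\mu)} .
\]
Here $\mathbf t=(t(\mu),t(\mu-1))=\big(2g+(4c-1)\mu,\ 2g-3\mu\big)+\cO(\mu^2)$. Up to $\cO(\mu^3)$,
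\begin{align*}
N(\mu)&=(1+\mu)^2+8g+8c\mu-10\mu^2-h\Big(1+\mu-\frac\mu c\Big)+\frac{\big(8+4\sqrt3+(7+4\sqrt3)\mu-2\mu^2\big)^2}{1+2\sqrt3-2\mu-\mu^2/2}\\
&=n_0+n_1\mu+n_2\mu^2,\\
N_\times&=n_0-(3s+\tfrac72)\mu^2 ,
\end{align*}
with
\[
n_0=\frac{679+424\sqrt3}{22},\qquad n_1=\frac{27361+16349\sqrt3}{484},\qquad n_2=\frac{47252+32986\sqrt3}{1331},\qquad s=\frac{27+12\sqrt3}{11}.
\]
Since $\mathbf t\cdot v=(9+5\sqrt3)\mu/\sqrt2+\cO(\mu^2)$, we find
\[
\Lambda=n_2+\frac{n_1}c+\frac{n_0}{2c^2}+3s+\frac72-(12+7\sqrt3)=\frac{614868+365781\sqrt3}{10648}.
\]
Finally $\alpha^2=\e^2/4+\cO(\e^4)$. In the original units this gives $\mathsf b_c=\mathtt c_{\kappa_c}\Lambda/(4c^2)$, which is \eqref{eq:b}.

As an independent check, Whitham's formal theory \cite{Wh} predicts $\mathsf b_c=\frac14\mathsf e_{11}T''(1)/T(1)$, where $T(k)=k^3\frac{8+K+2K^2}{(1+K)(1-2K)}$ and $K=\kappa_ck^2$. This is the same number.

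\end{document}
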